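# Local regularity and asymptotics for the volume preserving mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(E(t))$ be a flat flow solution of the volume preserving mean curvature flow, starting from a bounded set of finite perimeter in $\mathbb R^{n+1}$. For $n\le2$ it is known that $E(t)$ approaches a union of equal balls. We prove this for every $n$. If the balls stay apart, in particular if there is only one, the flow is smooth after a finite time and converges exponentially. Smoothness comes from a Brakke-type local regularity theorem for flat flows, valid up to the final time. Following Lahiri, we prove it by restarting the flow at times which accumulate at the time of interest.

**Contents.** 1 Introduction. 2 Preliminaries. 3 The distance function. 4 Local measure bounds. 5 Graphical representability. 6 Height bound and restart. 7 Long time behaviour. A Curvature estimates.

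## 1 Introduction

**Overview.** Smooth bounded sets $E(t)\subset\mathbb R^{n+1}$ move by volume preserving mean curvature flow if their outer normal velocity is
$$V=\lambda(t)-H,\tag{1.1}$$
where $H$ is the mean curvature and $\lambda(t)$ is its average. Convex sets converge to a ball by Huisken [Hu], and so do nearly spherical sets by Escher and Simonett [ES]. In general singularities occur. Global weak solutions, called flat flows, were constructed by Mugnai, Seis and Spadaro [MSS] and by Julin [Ju], using the scheme of [ATW], [LS].

The long time behaviour of flat flows has been determined in $\mathbb R^2$ and $\mathbb R^3$. There Julin and Niinikoski [JN] proved that the flow approaches a union of equal balls. Exponential rates are due to [JMPS] and [JMOS], and eventual regularity was recently obtained by Arya, Jeon and Julin [AJJ]. In higher dimensions the asymptotics are known for a fixed time step [MPS]. To our knowledge the question is open for the flat flow itself. The obstacle is that the dissipation controls $H-\lambda$ only in $L^2$, whereas the quantitative Alexandrov theorem of [JN] needs $L^n$.

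For mean curvature flow, an $L^2$ bound in space-time is enough for Brakke's local regularity theorem [Br]. Lahiri [La] extended that theorem up to the final time, and Kasai and Tonegawa [KT] and Stuvard and Tonegawa [ST] treated forcing terms. These results do not apply to (1.1). The multiplier is only square integrable in time, which is the critical case excluded in [KT], [ST]. Also, as [AJJ] points out, neither Brakke's inequality nor Huisken's monotonicity formula is available for the volume preserving flat flow. For the unconstrained scheme, Brakke's inequality was recently proved in ambient dimension at most seven by De Gennaro and Stuvard [DS].

**Results of the present article.** Let $n\ge1$, and normalise the volume to that of the unit ball $B_1$. A flat flow comes with limits $\mu_t$ of the discrete perimeter measures and a limit $\lambda\in L^2_{\rm loc}$ of the discrete multipliers, see Remark 4.2. The total mass $p(t)=\mu_t(\mathbb R^{n+1})$ is non-increasing. Constants may depend on $n$ and on a bound $P_0$ for the initial perimeter.

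Our main result describes every flat flow at large times.

**1.1 Theorem.** *For every flat flow $(E(t))$ there exists an $N\in\mathbb N$ such that, with $R:=N^{-1/(n+1)}$, the following holds:*

*There are unions $\mathcal B(t)$ of $N$ disjoint open balls of radius $R$ such that, as $t\to\infty$,*
$$|E(t)\triangle\mathcal B(t)|\to0,\qquad \operatorname{dist}_{\mathcal H}(\operatorname{spt}\mu_t,\partial\mathcal B(t))\to0 .$$
*Moreover $P(E(t))$ and $p(t)$ both converge to $N^{1/(n+1)}P(B_1)$.*

Let $\operatorname{gap}(t)$ be the least distance between two balls of $\mathcal B(t)$, with $\operatorname{gap}(t)=\infty$ if $N=1$.

**1.2 Theorem.** *Suppose $\limsup_{t\to\infty}\operatorname{gap}(t)>0$. This holds in particular if $P(E(0))<2^{1/(n+1)}P(B_1)$.*

*Then after a finite time $(E(t))$ is a smooth solution of (1.1). Moreover it converges exponentially, in every $C^j$ norm, to a union of $N$ balls with disjoint closures.*

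Theorem 1.2 rests on a local statement: a flat flow which lies in a thin slab and has less than two sheets is a smooth graph. We write points as $(x,z)\in\mathbb R^n\times\mathbb R$.

**1.3 Theorem.** *For every $\gamma\in(0,1)$ there exists a $\delta\in(0,1)$ such that the following holds:*

*Let $\rho\in(0,\delta]$, $t_0>\rho^2$ and let $(E(t))$ be a flat flow. Suppose that for all $t\in[t_0-\rho^2,t_0)$*
$$\operatorname{spt}\mu_t\cap B(0,\rho)\subset\{|z|\le\delta\rho\},\tag{1.2}$$
$$\mu_t(B(0,\rho))\le(2-\gamma)\omega_n\rho^n,\tag{1.3}$$
$$p(t_0-\rho^2)-p(t)\le\delta.\tag{1.4}$$
*Suppose also that, up to null sets, $E(t)$ contains the part of $B(0,\rho)$ below the slab and misses the part above it. Set $I:=(t_0-\rho^2/8,t_0)$.*

*Then there exists a $u:B^n(0,\rho/8)\times I\to\mathbb R$ such that, inside $B(0,\rho/8)$, the set $E(t)$ is the subgraph and $\operatorname{spt}\mu_t$ is the graph of $u(\cdot,t)$. Moreover $|D^ju|\le C_j\rho^{1-j}$ for all $j\ge1$, and $u$ is absolutely continuous in $t$ with*
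$$\partial_tu=\Big(\delta_{ij}-\frac{D_iuD_ju}{1+|Du|^2}\Big)D_{ij}u+\lambda(t)\sqrt{1+|Du|^2}.\tag{1.5}$$

**1.4 Remark.** Since $p$ is monotone, (1.4) holds at every $t_0$ once $\rho$ is small. If $\operatorname{gap}(t)\to0$, our proof gives smoothness only away from the contact points, and we do not show that the centres converge. In the plane, [JMPS] gives convergence in that case too.

**Organisation and sketch of the proof.** Section 2 collects facts about the discrete scheme. Section 3 shows that the distance to the discrete boundary satisfies a family of parabolic inequalities. For mean curvature flow the simplest of these goes back to Soner [So].

Section 4 localises the energy inequality, as Laux and Otto [LO] did for thresholding. Our inequality is too weak for a monotonicity formula. Instead, integrality and a constancy argument restore the bound of one sheet at each new scale.

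Section 5 proves a decay of flatness in cylinders that only extend backwards in time. Counting contact points from both sides is an idea of Savin [Sa], and a discrete decay of flatness in $\mathbb R^3$ is proved in [AJJ]. The outcome is a Lipschitz graph.

Section 6 uses the key idea of [La, Sections 4 and 5]. We restart a smooth graphical flow at times approaching $t$. The curvature estimates for these flows deteriorate polynomially, while a height bound of arbitrarily high order ties them to the weak flow. This proves Theorem 1.3.

Section 7 follows the pattern of [La, Section 7]: identify a static limit, then apply local regularity. The limit is identified by a Heintze–Karcher argument, compare [MR], [DM], [JN]. The new point is that the error $H-\lambda$ enters as a time derivative of the distance function. It therefore disappears on averaging in time, and no $L^n$ bound is needed. Appendix A contains the curvature estimates.

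## 2 Preliminaries

**Notation.**

- $B(X,r)$ and $B^n(x,r)$ are open balls in $\mathbb R^{n+1}$ and $\mathbb R^n$, and $\omega_n=|B^n(0,1)|$.
- $P$ is the perimeter and $\nu$ the outer normal. The principal curvatures $\kappa_i$ are positive for balls, and $H=\sum\kappa_i$.
- The time step $h$ is always small depending on $n$ and $P_0$. If a statement requires $h$ to be small depending on further parameters, then in an indirect proof we may take $h$ as small as we like compared with them.

**Flat flow.**

**2.1 Definition.** Let $E_0$ be bounded with $|E_0|=|B_1|$ and $P(E_0)\le P_0$. Let $d_k$ be the signed distance to $\partial E_k$, positive in $E_k$. For $k\ge1$ let $E_k$ minimise
$$P(F)+\frac1h\int_{F\triangle E_{k-1}}|d_{k-1}|\qquad\text{among sets with }|F|=|B_1|.$$
Set $E^h(t):=E_k$ for $t\in[kh,(k+1)h)$. A *flat flow* is a family $(E(t))$ with $E^h(t)\to E(t)$ in $L^1$ for all $t$, along a sequence $h\to0$.

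We write $\mu_k$ for the perimeter measure of $E_k$, and set
$$S_k:=E_k\triangle E_{k-1},\quad m_k:=h^{-1}|d_{k-1}|\chi_{S_k},\quad \mathcal D_k:=\int m_k,\quad v_k:=(\mathcal D_k/h)^{1/2}.$$
Comparison with $E_{k-1}$ gives
$$P(E_k)+\mathcal D_k\le P(E_{k-1}).\tag{2.1}$$

**Important results.**

**2.2 Proposition** ([Ju], see also [MSS]). *For $k\ge1$ the minimiser $E_k$ exists and can be taken bounded and open. It has the following properties.*

1. *$|d_{k-1}|\le C\sqrt h$ on $S_k\cup\partial E_k$.*
2. *For $X\in\partial E_k$ and $r\le K\sqrt h$ we have $cr^n\le\mu_k(B(X,r))\le Cr^n$, and both $E_k$ and its complement have volume at least $cr^{n+1}$ in $B(X,r)$. Here $c,C$ also depend on $K$.*
3. *$E_k$ is an almost minimiser of perimeter. Its reduced boundary is a $C^2$ hypersurface and contains every point at which a ball touches $\partial E_k$ from one side. On it, $V_k:=-d_{k-1}/h$ equals $\lambda_k-H$ for a constant $\lambda_k$. For every $C^1$ vector field $Z$,*
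$$\int\operatorname{div}_{\mu_k}Z\,d\mu_k=\lambda_k\int_{E_k}\operatorname{div}Z-\int V_k\,Z\cdot\nu\,d\mu_k.\tag{2.2}$$

We also use Allard's compactness theorem [Al]: integral varifolds with locally bounded mass and first variation subconverge to an integral varifold.

The next estimates are standard, compare [LS], [Ju]. For a function $\zeta$, let $U_\zeta$ be the $C\sqrt h$-neighbourhood of its support.

**2.3 Lemma.** *We have $\|V_k\|_{L^2(\mu_k)}\le Cv_k$ and $|\lambda_k|\le C(1+v_k)$. If $|D\zeta|\le L$, then*
$$h\int\zeta^2V_k^2\,d\mu_k\le C\int_{U_\zeta}(\zeta^2+hL^2)\,m_k.\tag{2.3}$$
*For $k\ge2$ we have $|S_k|\le Chv_k$.*

*Proof.* Let $X\in\partial E_k$ and $s:=|d_{k-1}(X)|>0$. The ball $B(X,s/2)$ lies on one side of $\partial E_{k-1}$, and $|d_{k-1}|$ is comparable to $s$ on it. The density estimates give
$$h\int_{B(X,s/2)}V_k^2\,d\mu_k\le Cs^{n+2}/h\le C\int_{B(X,s/10)}m_k .$$
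Vitali's covering theorem yields (2.3) and the first estimate.

By the relative isoperimetric inequality on cubes, there is a $Y_0$ with $|E_k\cap B(Y_0,1)|\ge c$. The field
$$Z(Y):=(Y-Y_0)(1+|Y-Y_0|^2)^{-1/2}\tag{2.4}$$
is bounded in $C^1$ and has positive divergence. Hence $\int_{E_k}\operatorname{div}Z\ge c$, and (2.2) bounds $\lambda_k$.

Let $k\ge2$. The density estimates for $E_{k-1}$ show that, for every cube $Q$ of side $\sqrt h$ and every $s>0$,
$$|Q\cap\{|d_{k-1}|\le s\}|\le Csh^{n/2}.\tag{2.5}$$
At most $Ch^{-n/2}$ cubes of a grid of this size meet $S_k$. Thus $|S_k|\le Cs+h\mathcal D_k/s$, and we take $s=hv_k$. ∎

Set $\Lambda_k:=C_0(1+v_k)$, with $C_0$ so large that $|\lambda_k|\le\Lambda_k$ and Lemma 4.1 holds. Define $d^h,\mu^h_t,\lambda^h$ piecewise constant in time, like $E^h$. Put
$$\xi^h(t):=\sum_{0<kh\le t}h\lambda_k,\qquad \mathcal F^h(J):=\sum_{kh\in J}h\Lambda_k^2 .$$
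By (2.1), for $t'<t$,
$$\mathcal F^h((t',t])\le C\big(t-t'+h+P(E^h(t'))-P(E^h(t))\big).\tag{2.6}$$
Also $|\xi^h(t)-\xi^h(t')|^2\le(t-t'+h)\mathcal F^h((t',t])$. The quantity $\mathcal F^h$ and the local inequalities below are invariant under parabolic rescaling. From Lemma 3.3 on, all time intervals lie in $[2h,\infty)$.

**2.4 Remark.** In [MSS] and [JN] the constraint is replaced by the penalty $h^{-1/2}\big||F|-|B_1|\big|$. Our proofs cover this scheme too, if the penalised energy replaces the perimeter in (2.1), in (2.6) and in the definition of $p$. Indeed Proposition 2.2 holds there, and our competitors have the volume of $E_k$. A step with $|E_k|\neq|B_1|$ has $|\lambda_k|=h^{-1/2}$, hence $\mathcal D_k\ge c$. Such steps do not occur where the loss of energy is small.

## 3 The distance function

In this section we transport the Euler–Lagrange equation along normal segments. All statements have a counterpart in the complement of $E_k$, with $d_k$, $\lambda_k$ and $\kappa_i$ replaced by their negatives.

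**3.1 Lemma.** *Let $k\ge1$. If $Y\in E_k$ and $X$ is a nearest point of $\partial E_k$, then*
$$d_k(Y)-d_{k-1}(Y)\ge h(\lambda_k-H(X))\ge h\big(\lambda_k-n/d_k(Y)\big).\tag{3.1}$$
*For every $b\in\mathbb R$ we have, as measures on $E_k$,*
$$\frac{d_k-d_{k-1}}h-\lambda_k+nb^2d_k-(1-bd_k)^2\Delta d_k\ \ge\ \sum_{i=1}^n\frac{d_k(\kappa_i-b)^2}{1-d_k\kappa_i}\ \ge0,\tag{3.2}$$
*where $\kappa_i$ is evaluated at the nearest point. For $l>0$ the functions $g_k:=\exp(-d_k^+/l)$ satisfy, as distributions on $\mathbb R^{n+1}$,*
$$\frac{g_k-g_{k-1}}h-\Delta g_k+\Big(\frac1{l^2}+\frac{\lambda_k}l\Big)g_k\chi_{E_k}\le\frac{\mu_k+m_k}l.\tag{3.3}$$

*Proof.* The ball $B(Y,d_k(Y))$ touches at $X$. So $X$ is a regular point and $\kappa_i\le1/d_k(Y)$. As $d_{k-1}$ is $1$-Lipschitz,
$$d_{k-1}(Y)\le d_{k-1}(X)+d_k(Y)=d_k(Y)-hV_k(X).$$
This gives (3.1).

The function $d_k$ is locally semiconcave in $E_k$. Hence $\Delta d_k$ is a locally finite measure with non-positive singular part. At almost every $Y$ the function is twice differentiable and $X$ is unique. Differentiating $Y=X-d_k\nu(X)$ there gives $d_k\kappa_i<1$ and $\Delta d_k=-\sum\kappa_i/(1-d_k\kappa_i)$. Now (3.2) follows from (3.1) and the identity
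$$\frac{(1-bd)^2\kappa}{1-d\kappa}-\kappa+b^2d=\frac{d(\kappa-b)^2}{1-d\kappa}.$$

For Borel sets $A\subset E_k$ the area formula gives
$$|A|=\iint\chi_A(X-s\nu(X))\prod_i(1-s\kappa_i)\,ds\,d\mu_k(X).\tag{3.4}$$
The inner integral runs over those $s>0$ for which $X$ is the nearest point of $X-s\nu(X)$. The product is at most $e^{-sH}$, and $H$ is bounded. So for continuous $\varphi\ge0$,
$$\limsup_{s\to0}\frac1s\int_{\{0<d_k<s\}}\varphi\le\mu_k(\varphi).\tag{3.5}$$

By convexity of the exponential, in $E_k$ we have
$$g_k-g_{k-1}\le l^{-1}\big(-g_k(d_k-d_{k-1})+hm_k\big).$$
There also $\Delta g_k=l^{-2}g_k-l^{-1}g_k\Delta d_k$. Together with (3.2) for $b=0$, this proves (3.3) inside $E_k$. Test that inequality with $\varphi\min\{d_k^+/s,1\}$ and let $s\to0$. By (3.5) the cut-off contributes at most $\mu_k(\varphi)/l$. Outside $E_k$ we have $\nabla g_k=0$ and $g_k-g_{k-1}\le hm_k/l$. Adding the two parts gives (3.3). ∎

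The first consequence replaces comparison with spheres.

**3.2 Lemma.** *Let $0\le t\le t'\le t+1$. A point at distance more than $C\sqrt{t'-t+h}$ from $\partial E^h(t)$ stays on the same side of the boundary, at positive distance from it, up to time $t'$.*

*Proof.* Set $s:=\sqrt{t'-t+h}$ and suppose $d^h(Y,t)\ge Ks$. By Proposition 2.2(1), one step lowers a positive distance by at most $Cs$. As long as $d_k(Y)\ge s$, inequality (3.1) bounds the total decrease by $ns+\sum h|\lambda_k|\le Cs$. For large $K$, induction on $k$ gives $d_k(Y)\ge s$ throughout. The complement is treated in the same way. ∎

The second consequence is a clearing out lemma.

**3.3 Lemma.** *There exists a $c_0>0$ such that the following holds:*

*Let $r\in(0,1]$ and let $h$ be small depending on $r$. Suppose $X\in\partial E^h(t)$ and $\mathcal F^h((t-r^2,t])\le c_0$. Then*
$$\int_{t-r^2}^t\mu^h_s(B(X,r))\,ds\ge c_0r^{n+2}.$$

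*Proof.* Otherwise take counterexamples with $c_0\to0$, and rescale to $r=1$, $X=0$, $t=0$. Add (3.3) with $l=1$ to its counterpart for the complement. Then $G^h:=e^{-|d^h|}$ satisfies
$$\frac{G_k-G_{k-1}}h-\Delta G_k+G_k\le2\mu_k+2m_k+|\lambda_k| .$$
The right side tends to zero in $B_1\times(-1,0)$. For $m_k$ this holds because, before rescaling, its space-time integral is at most $hP_0$.

A weak limit $G\le1$ therefore satisfies $\partial_tG-\Delta G+G\le0$. By the strong maximum principle, $G\le1-c$ in $B(0,1/2)\times(-1/4,0)$. But Lemma 3.2 gives $G(Y,s)\ge\exp(-|Y|-C\sqrt{|s|})$, a contradiction. ∎

## 4 Local measure bounds

Here we show that a flow in a thin slab with less than two sheets has almost exactly one sheet. We begin by comparing $E_k$ with sets that agree locally with $E_{k-1}$.

**4.1 Lemma.** *Let $k\ge2$. For non-negative $\varphi\in C_c^\infty(\mathbb R^{n+1})$ we have*
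$$\mu_k(\varphi)+\int\varphi\,m_k\le\mu_{k-1}(\varphi)+\int_{S_k}(|D\varphi|+\Lambda_k\varphi).\tag{4.1}$$
*For non-negative $\zeta\in C_c^\infty(\mathbb R^{n+1})$ with $|D\zeta|\le L$ we have*
$$\mu_k(\zeta^2)+ch\int\zeta^2V_k^2\,d\mu_k\le(1+Ch\Lambda_k^2)\mu_{k-1}(\zeta^2)+ChL^2\mu_{k-1}(U_\zeta).\tag{4.2}$$

*Proof.* Write $\mathcal D(G):=h^{-1}\int_{G\triangle E_{k-1}}|d_{k-1}|$. We claim that, whenever $G\triangle E_k\subset S_k$,
$$P(E_k)+\mathcal D_k\le P(G)+\mathcal D(G)+\Lambda_k|G\triangle E_k|.\tag{4.3}$$
By (2.1) we may assume $P(G)\le P_0$. As $|S_k|\le C\sqrt h$, the field (2.4) satisfies $\int_G\operatorname{div}Z\ge c$. So there is an $s$ with $|s|\le C|G\triangle E_k|$ such that $\Phi:=\mathrm{id}+sZ$ gives $|\Phi(G)|=|E_k|$. Clearly $P(\Phi(G))\le P(G)+C|s|$.

The set $\Phi(G)\triangle E_{k-1}$ is covered by $\Phi(G\triangle E_{k-1})$ and $\Phi(E_{k-1})\triangle E_{k-1}$. The latter has measure at most $C|s|$, and $|d_{k-1}|\le C|s|$ on it. Hence
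$$\mathcal D(\Phi(G))\le(1+C|s|)\mathcal D(G)+C|s|(|S_k|+|s|)/h\le\mathcal D(G)+C(1+v_k)|s| .$$
Minimality of $E_k$ gives (4.3).

Apply (4.3) to the set that equals $E_{k-1}$ in $W:=\{\varphi>a\}$ and $E_k$ elsewhere. For almost every $a>0$ this gives
$$\mu_k(W)+\int_Wm_k\le\mu_{k-1}(W)+\mathcal H^n(S_k\cap\partial W)+\Lambda_k|S_k\cap W|.$$
Integration in $a$ yields (4.1).

For (4.2) take $\varphi=\zeta^2$. Let $Q$ be a grid cube of side $\sqrt h$ meeting $S_k\cap\operatorname{spt}\zeta$, and set $\bar\zeta:=\max_Q\zeta$. We claim
$$\int_{Q\cap S_k}\Big(2L\zeta+\Lambda_k\zeta^2-\frac{\zeta^2|d_{k-1}|}{2h}\Big)_+\le Ch(L^2+\Lambda_k^2\bar\zeta^2)h^{n/2}.$$
If $\bar\zeta\le CL\sqrt h$, this follows from $|Q|=h^{(n+1)/2}$. Otherwise $\zeta\ge\bar\zeta/2$ on $Q$. The integrand is then at most $M:=2L\bar\zeta+\Lambda_k\bar\zeta^2$, and it vanishes unless $|d_{k-1}|\le8hM/\bar\zeta^2$. So the claim follows from (2.5).

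A fixed dilate $Q^*$ of $Q$ has $\mu_{k-1}(Q^*)\ge ch^{n/2}$, and $\bar\zeta^2\le2\zeta^2+ChL^2$ on $Q^*$. Sum over the cubes and use $h\Lambda_k^2\le C$. This proves (4.2) with $\frac12\int\zeta^2m_k$ as the second term. Finally use (2.3), noting that $\int_{Q}m_k\le Ch^{n/2}$. ∎

**4.2 Remark.** Consider bounded time intervals. By Lemma 3.2 the sets $E^h(t)$ are uniformly bounded. By (4.1) and Lemma 2.3, the variation of $t\mapsto\mu^h_t(\varphi)$ is uniformly bounded. By (2.6), $\lambda^h$ is bounded in $L^2$.

We fix a subsequence along which $\mu^h_t\to\mu_t$ for every $t$, $\lambda^h\rightharpoonup\lambda$, and $\xi^h\to\xi:=\int_0^t\lambda$ locally uniformly. Then $p(t)=\lim P(E^h(t))\ge P(E(t))$.

**4.3 Lemma.** *For all $\gamma,\eta\in(0,1)$ there exists a $\delta_1>0$ such that the following holds:*

*Let $r\in(0,1]$, $J:=(t_0-r^2,t_0]$, and let $h$ be small depending on $r,\gamma,\eta$. Suppose $\mathcal F^h(J)\le\delta_1$. Suppose $\partial E^h(t)\cap B(0,r)\subset\{|z|\le\delta_1r\}$ for $t\in J$, and*
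$$\int_J\big(\mu_t^h(B(0,r))-(2-\gamma)\omega_nr^n\big)_+dt\le\delta_1r^{n+2}.$$

*Then $\mu^h_t(B(X,s))\le\omega_ns^n+\eta r^n$ whenever $B(X,s)\subset B(0,3r/4)$ and $t\in[t_0-r^2/2,t_0]$.*

*Proof.* Consider a sequence of such flows $\mu^j$ with $\delta_1\to0$ and $h\to0$, rescaled to $r=1$, $t_0=0$. Let $t_j\in[-1/2,0]$ and let $\zeta\in C_c^\infty(B_1)$ be non-negative. It suffices to show
$$\limsup_j\mu^j_{t_j}(\zeta^2)\le\int_{\{z=0\}}\zeta^2 .$$

Fix $s<1$ with $\operatorname{spt}\zeta\subset B(0,s)$ and $2-\gamma/2<2s^n$. Sum (4.2) for a cut-off equal to one on $B(0,s)$, starting from a time before $-3/4$ at which $\mu^j_t(B_1)\le2\omega_n$. On $(-3/4,0]$ this bounds $\mu^j_t(B(0,s))$ and $\iint_{B(0,s)}V^2$. Hence it also bounds $\iint_{B(0,s)}H^2$.

Given $\tau\in(0,1/4)$, for large $j$ we find $t_j'\in(t_j-\tau,t_j)$ at which
$$\mu^j_{t'_j}(B_1)\le(2-\gamma/2)\omega_n,\qquad\int_{B(0,s)}H^2\,d\mu^j_{t'_j}\le C(s)/\tau .$$
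By Allard's theorem these boundaries subconverge in $B(0,s)$ to an integral varifold $\vartheta\,\mathcal H^n\llcorner\{z=0\}$ with mean curvature in $L^2$. Tangential variations show $\vartheta\in W^{1,1}$. Being integer valued, $\vartheta$ is constant, and the choice of $s$ gives $\vartheta\le1$.

Sum (4.2) from $t'_j$ to $t_j$. This gives the desired bound up to an error $C(\zeta)\tau$. Now let $\tau\to0$. ∎

## 5 Graphical representability

In this section we obtain a Lipschitz graph under the assumptions of Theorem 1.3. We measure flatness against a plane that moves with speed $\lambda^h$. In this way the multiplier drops out of (3.2) exactly.

**5.1 Definition.** Let $e$ be a unit vector. The flow $E^h$ is *$(r,\varepsilon,e)$-flat at $(X_0,t_0)$* if, for all $t\in(t_0-r^2,t_0]$ and $Y\in B(X_0,r)$,
$$\big|d^h(Y,t)+(Y-X_0)\cdot e-\xi^h(t)+\xi^h(t_0)\big|\le\varepsilon r,\qquad\mu_t^h(B(X_0,r))\le\tfrac32\omega_nr^n .$$

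**5.2 Proposition.** *There exist $\theta,\varepsilon_1\in(0,1)$ and $C_1$ such that the following holds:*

*Let $r\in(0,1]$, $\varepsilon\in(0,\varepsilon_1]$, and let $h$ be small depending on $r,\varepsilon$. Suppose $X_0\in\partial E^h(t_0)$, $\mathcal F^h((t_0-r^2,t_0])\le\varepsilon_1$, and $E^h$ is $(r,\varepsilon,e)$-flat at $(X_0,t_0)$.*

*Then $E^h$ is $(\theta r,\varepsilon/2,e')$-flat at $(X_0,t_0)$ for some $e'$ with $|e'-e|\le C_1\varepsilon$.*

*Proof.* The constants $\theta\le1/16$ and $C_1$ are fixed at the end and depend only on $n$. Suppose there are counterexamples with $\varepsilon_1\to0$. We may assume $r=1$, $X_0=0$, $t_0=0$, $e=e_{n+1}$ and $\xi^h(0)=0$. We omit the sequence index.

We have $\sup|\xi^h|\to0$, so Lemma 4.3 applies with $\eta\to0$. It gives the measure bound at scale $\theta$. For the bound on the distance, set
$$U:=\varepsilon^{-1}(d^h+z-\xi^h),\qquad|U|\le1 .$$
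Since $|\nabla d^h|=1$ almost everywhere,
$$2\partial_zU=\varepsilon|\nabla U|^2\ge0.\tag{5.1}$$

*Step 1: two limits.* Work in $\{|x|<1/2,\ |z|<1/8\}\times(-1,0)$. On compact subsets of the lower half $\{z<0\}$, inequality (3.2) with $b=0$ reads
$$\frac{U_k-U_{k-1}}h-\Delta U_k\ge\frac{q_k}\varepsilon,\qquad q_k:=\sum_i\frac{d_k\kappa_i^2}{1-d_k\kappa_i}.\tag{5.2}$$
Let $\varphi$ be a cut-off. Testing with $\varphi^2$ shows that the left side has locally bounded mass, and that $\iint q\le C\varepsilon$ locally. Testing with $(1-U_k)\varphi^2$ gives a local bound for $\iint|\nabla U|^2$.

Thus $U$ is bounded in $L^2_tH^1_x$, and its spatial mollifications have bounded variation in time. So a subsequence converges in $L^1$. By (5.1) the limit $w^-$ does not depend on $z$, and by (5.2) it is a supersolution of the heat equation. In the upper half we obtain a subsolution $w^+(x,t)$ in the same way. By (5.1), $w^-\le w^+$.

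*Step 2: $w^-=w^+$ almost everywhere for $t>-1/2$.* Otherwise, by Lebesgue's density theorem, there are a number $a$ and a small cylinder $Q=B^n(x_0,s)\times J$ such that $w^-<a<w^+$ on nine tenths of $Q$.

Let $A$ be the set of $(x,z,t)$ with $(x,t)\in Q$ and $-1/8<z<-1/16$ at which $U<a$ and $q\le\sqrt\varepsilon$. By Step 1, $|A|\ge(9/10-o(1))|Q|/16$.

Let $(Y,t)\in A$, with nearest boundary point $X$. Since $X$ lies within $\varepsilon$ of the plane $\{z=\xi^h(t)\}$, we have $\nu(X)\cdot e_{n+1}=1-O(\varepsilon)$. The bound on $q$ gives $\kappa_i(X)=o(1)$. Moreover
$$z(X)\le z(Y)+d^h(Y,t)<\xi^h(t)+\varepsilon a .$$
By (3.4), the points $X$ obtained in this way carry $\mu_t^h\,dt$-measure at least $(9/10-o(1))|Q|$.

The upper half yields another set of boundary points with the same measure bound, on which $z>\xi^h(t)+\varepsilon a$. The two sets are disjoint, and both lie in $B((x_0,0),s+o(1))$. This contradicts Lemma 4.3.

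Hence $w:=w^\pm$ solves the heat equation in $B^n(0,1/2)\times(-1/2,0)$. As $|w|\le1$, it has interior derivative bounds up to $t=0$.

*Step 3: uniform convergence up to the final time.* Let $|x_1|\le1/8$, $Y_1=(x_1,-1/16)$ and $t_1\in[-1/4,0]$. Let $\phi$ be the backward heat kernel of $\mathbb R^{n+1}$ with pole $(Y_1,t_1+\varepsilon^4)$. Multiply it by a fixed cut-off supported in $B(Y_1,1/32)\times\{t>t_1-1/8\}$ and equal to one near $(Y_1,t_1)$.

Then $(\partial_t+\Delta)\phi$ is uniformly bounded. Test (5.2) with $\phi$, sum by parts up to time $t_1$, and subtract the corresponding identity for $w$. Since $h$ is negligible compared with $\varepsilon$,
$$\int(U-w)(\cdot,t_1)\,\phi(\cdot,t_1)\ge-C\|U-w\|_{L^1(\{z<0\})}-o(1)=-o(1).$$
Now $\phi(\cdot,t_1)$ is an approximate identity of width $\varepsilon^2$, while $U$ is $2/\varepsilon$-Lipschitz. So $U\ge w-o(1)$ at height $-1/16$. Likewise $U\le w+o(1)$ at height $1/16$. By (5.1),
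$$U\to w\quad\text{uniformly on }\{|x|\le1/8,\ |z|\le1/16\}\times[-1/4,0].$$

*Step 4: conclusion.* As $d^h(0,0)=0$, we have $w(0,0)=0$. Thus $|w-Dw(0,0)\cdot x|\le C_2\theta^2$ for $|x|\le\theta$ and $-\theta^2\le t\le0$, and $|Dw(0,0)|\le C_2$, with $C_2=C_2(n)$.

Let $e'$ be the unit vector in the direction $(-\varepsilon Dw(0,0),1)$. On the cylinder of radius $\theta$,
$$|d^h+Y\cdot e'-\xi^h|\le(C_2\theta^2+o(1))\varepsilon .$$
For $C_2\theta\le1/4$ and $C_1=2C_2$ this is a contradiction. ∎

Iterating Proposition 5.2 and letting $h\to0$ gives the graph.

**5.3 Proposition.** *Under the assumptions of Theorem 1.3, with $\delta$ small, there is a function $u$ on $B^n(0,\rho/3)\times(t_0-\rho^2/4,t_0)$ with*
$$|Du|\le C\sqrt\delta,\qquad|u(x,t)-u(x,t')|\le C|t-t'|^{1/2}.$$
*In $B(0,\rho/3)$, the set $E(t)$ is its subgraph and $\operatorname{spt}\mu_t$ is its graph.*

*Moreover let $d$ be the signed distance to the graph, positive below it. In $\{|x|<3\rho/10,\ |z|<\rho/100\}$ the function $d-\xi$ is a supersolution of the heat equation where $d>0$, and a subsolution where $d<0$.*

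*Proof.* Choose $\sigma\in(0,1/8)$ with $(2-\gamma)(1-\sigma)^{-n}\le2-\gamma/2$, and set $r:=(1-\sigma)\rho$. Fix $t_*<t_0$ close to $t_0$, and let $h$ be small. By (1.4) and (2.6), $\mathcal F^h((t_0-\rho^2,t_*])\le C\delta$.

By (1.2) and Lemma 3.3 with radius $\delta\rho/2$,
$$\partial E^h(t)\cap B(0,r)\subset\{|z|\le2\delta\rho\}\qquad\text{for }t\in(t_*-r^2,t_*].$$
By $L^1$ convergence, which is uniform in time, $E^h(t)$ lies on the lower side. By (1.3) and dominated convergence, Lemma 4.3 applies on this cylinder with $\gamma/2$.

It follows that $E^h$ is $(\rho/16,C\sqrt\delta,e_{n+1})$-flat at every boundary point in $B(0,\rho/2)\times[t_*-\rho^2/4,t_*]$. We apply Proposition 5.2 repeatedly at each such point. The number of admissible steps tends to infinity as $h\to0$, and all normals stay within $C\sqrt\delta$ of $e_{n+1}$. Hence any two such boundary points at the same time satisfy
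$$|z-z'|\le C\sqrt\delta\,|x-x'|+o(1)\qquad(h\to0).$$

Every vertical line over $B^n(0,\rho/3)$ meets the boundary in the slab. Lemma 3.2 gives continuity in time up to $o(1)$. So the boundaries converge uniformly to the graph of a function $u$ with the stated bounds, and $d^h\to d$ uniformly in the stated region.

The descriptions of $E(t)$ and $\operatorname{spt}\mu_t$ follow. Inequality (3.2) with $b=0$ and its counterpart pass to the limit. Finally let $t_*\to t_0$. ∎

## 6 Height bound and restart

Here we prove Theorem 1.3. We rescale to $\rho=1$ and take $u$ from Proposition 5.3. For small $\delta$ we have $\int\lambda^2\le1/2$ on its time interval.

The following estimate plays the part of [La, Proposition 4.1]. It says that for a short time $u$ agrees with a smooth graphical flow to infinite order.

**6.1 Lemma.** *There exists a $\tau_0\in(0,1/8)$ such that the following holds:*

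*Let $\tau\le\tau_0$ and $[t_1,t_1+\tau]\subset(t_0-1/4,t_0)$. Then there is a solution $f$ of (1.5) on $\mathbb R^n\times(t_1,t_1+\tau]$ with*
$$|D^jf(\cdot,t)|\le C_j(t-t_1)^{(1-j)/2}\quad\text{for all }j\ge1.$$
*Moreover $|u-f|\le Ce^{-c/\sqrt\tau}$ on $B^n(0,1/5)\times(t_1,t_1+\tau]$.*

*Proof.* We may assume $t_1=0$ and $\xi(0)=0$. Extend $u(\cdot,0)$ from $B^n(0,1/4)$ to a periodic function with Lipschitz constant at most $C\sqrt\delta$. Approximate this function uniformly by smooth ones, and approximate $\lambda$ in $L^2$ by smooth $\lambda^i$ with primitives $\xi^i$.

Lemma A.1 gives solutions $f^i$ with forcing $\lambda^i$ and the stated derivative bounds. They are uniformly $\frac12$-Hölder in time. So a subsequence converges to a solution $f$ of (1.5), and $|u-f^i|\le M\sqrt\tau+o(1)$ over $B^n(0,1/4)$, for a constant $M$.

Set
$$\psi:=M\sqrt\tau\,\exp\Big(\beta(t)+\frac{\sqrt{|x|^2+\tau}-1/4}{\sqrt\tau}\Big),\qquad\beta(t):=K\int_0^t\Big(\frac1\tau+\frac1{\sqrt{s\tau}}+\frac{|\lambda^i(s)|}{\sqrt\tau}\Big)ds .$$
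Then $\beta\le CK$, $|D\psi|\le\psi/\sqrt\tau$ and $|D^2\psi|\le C\psi/\tau$. The coefficients in (1.5) are Lipschitz functions of the gradient, and $|D^2f^i|\le C/\sqrt t$. Hence, for a large constant $K$, the function $f^i-\psi$ is a strict subsolution of the equation with forcing $\lambda^i$.

Fix a small $\eta>0$. Let $\Sigma_t$ be the graph of $f^i-\psi-9\eta$ over the closed disc of radius $1/4$. For small $\tau_0$ it lies in the region of Proposition 5.3. Put $d^i:=d-\xi+\xi^i$. For large $i$ we have $|d^i-d|<\eta$. Also $d^i>2\eta$ on $\Sigma_0$ and on the boundary of each $\Sigma_t$.

We claim that $d^i>2\eta$ on all of $\Sigma_t$. Otherwise equality occurs at a first time $t'$ and an interior point $Y_0$, where $d>0$. Let $\sigma$ be the signed distance to $\Sigma_t$, positive below it. As $d^i$ is $1$-Lipschitz in space, $d^i\ge2\eta+\sigma$ above $\Sigma_t$ near $Y_0$, for $t\le t'$.

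Along the segment from $Y_0$ to a nearest point of the graph of $u(\cdot,t')$, the function $d^i$ decreases at unit rate. So this segment is the upward normal to $\Sigma_{t'}$, and on its initial part $2\eta+\sigma$ touches $d^i$ from below. Proposition 5.3 gives $\partial_t\sigma-\Delta\sigma\ge\lambda^i$ at those points. Letting them tend to $Y_0$, we find $V\ge\lambda^i-H$ for $\Sigma_{t'}$ at $Y_0$. This contradicts the strict subsolution property.

Thus $u>f^i-\psi-9\eta$. The upper bound is symmetric. Over $B^n(0,1/5)$ we have $\psi\le Ce^{-c/\sqrt\tau}$. Let $i\to\infty$ and then $\eta\to0$. ∎

*Proof of Theorem 1.3.* Fix $t\in I$. For $\tau_i:=4^{-i}\tau_0$ let $f_i$ be the solution from Lemma 6.1, started at time $t-\tau_i$. At time $t$ and over $B^n(0,1/5)$,
$$\|f_{i+1}-f_i\|_{C^0}\le Ce^{-c/\sqrt{\tau_i}},\qquad\|f_{i+1}-f_i\|_{C^{2j}}\le C_j\tau_i^{-j}.$$
By interpolation, $\sum_i\|f_{i+1}-f_i\|_{C^j}\le C_j$. Since $f_i(\cdot,t)\to u(\cdot,t)$, this proves the derivative bounds, uniformly as $t\to t_0$.

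Now let $f$ be started at time $t-\tau$. By interpolation again, $u$ and $f$ differ by at most $Ce^{-c/\sqrt\tau}$ in $C^2$ during $[t-\tau/2,t]$. So $u$ satisfies the time-integrated form of (1.5) on this interval, up to an error of that size. Sum over a partition with mesh $\tau/2$ and let $\tau\to0$. This gives (1.5). ∎

## 7 Long time behaviour

Here we prove Theorems 1.1 and 1.2. We first characterise unions of balls by their distance function. The last step of the argument is the one in Reilly's proof of Alexandrov's theorem [Re].

**7.1 Lemma.** *Let $\Omega$ be a bounded open subset of a finite disjoint union of copies of $\mathbb R^{n+1}$. Let $d$ be the distance to its complement, and let $R>0$. Suppose $d\le R$, and*
$$(R-d)\big(n+(R-d)\Delta d\big)\le0\quad\text{in }\Omega,\tag{7.1}$$
$$\frac1l\int_\Omega e^{-d/l}\le\frac{(n+1)|\Omega|}R\quad\text{for all }l>0.\tag{7.2}$$

*Then every component of $\Omega$ is a ball of radius $R$.*

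*Proof.* Set $w:=(R-d)^2/2$, so that $\Delta w=1-(R-d)\Delta d$. The set $\{d=R\}$ is Lebesgue null, and the measure $(R-d)\Delta d$ vanishes on it. Hence (7.1) gives $\Delta w\ge n+1$ in $\Omega$.

Test with $1-e^{-d/l}$, which vanishes on $\partial\Omega$. By (7.2),
$$\int_\Omega(1-e^{-d/l})\,\Delta w=\frac1l\int_\Omega e^{-d/l}(R-d)\le(n+1)|\Omega| .$$
Letting $l\to0$ shows $\Delta w=n+1$. In particular $w$ is smooth.

Take the Laplacian of $|\nabla w|^2=2w$. This gives $|D^2w|^2=n+1=(\Delta w)^2/(n+1)$, so $D^2w$ is the identity. On each component we get $w=|Y-Y_0|^2/2$, that is, $d=R-|Y-Y_0|$. Since $d$ vanishes on its boundary, the component is $B(Y_0,R)$. ∎

Fix a flat flow. Set $p_\infty:=\lim_{t\to\infty}p(t)$ and $R:=(n+1)|B_1|/p_\infty$. Next we show that a discrete flow which loses almost no perimeter is close to a static union of balls.

**7.2 Proposition.** *Let $h_j\to0$ and $t_j\ge3$, and suppose $P(E^{h_j}(t_j\pm2))\to p_\infty$.*

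*Then $N:=R^{-n-1}$ is an integer. Along a subsequence there are unions $\mathcal B_j$ of $N$ disjoint balls of radius $R$ such that, uniformly for $t\in[t_j-1/2,t_j+1]$,*
$$|E^{h_j}(t)\triangle\mathcal B_j|\to0,\qquad\operatorname{dist}_{\mathcal H}(\partial E^{h_j}(t),\partial\mathcal B_j)\to0 .$$
*Moreover $\mu^{h_j}_t-\mathcal H^n\llcorner\partial\mathcal B_j\to0$ in the bounded Lipschitz norm, uniformly for these $t$.*

*Proof.* Shift $t_j$ to $0$, and write $E^j,\mu^j,d^j,\lambda^j$. By (2.1), the sum of $hv_k^2$ over $(-2,2]$ tends to zero. By (2.6), Lemma 3.3 applies at each fixed radius $r\le r_0$ for large $j$, where $r_0>0$ is a constant.

*Step 1: compactness.* By Lemma 3.3, a $2r_0$-separated subset of $\partial E^j(-1)$ has a bounded number of points. Every point of $E^j(t)$ is within distance one of the boundary, by the volume constraint. So by Lemma 3.2, all sets $E^j(t)$ with $|t|\le1$ lie in a bounded number of balls of bounded radius.

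Along a subsequence these balls form groups of bounded diameter whose mutual distances diverge. We translate each group into its own copy of $\mathbb R^{n+1}$. All sets now lie in one compact set.

*Step 2: the limit is static.* Since $\sum|S_k|\le C\sum hv_k\to0$, a subsequence of $E^j(t)$ converges in $L^1$ to a fixed set, uniformly for $|t|\le1$. Let $\mu$ be a limit of $\mu^j_{-1}$. The error terms in (4.1) sum to at most $C(\varphi)\sum h(v_k+v_k^2)\to0$. So every limit of measures $\mu^j_{s_j}$ with $|s_j|\le1$ is at most $\mu$. Both have mass $p_\infty$, hence they are equal.

By Lemma 3.3, every limit point $X$ of boundaries $\partial E^j(s_j)$ with $s_j\in[-1/2,1]$ satisfies $\mu(\overline B(X,r))\ge c_0r^n$ for all $r\le r_0$. Therefore $\partial E^j(t)\to\operatorname{spt}\mu$ in Hausdorff distance, uniformly for these times, and $\mathcal H^n(\operatorname{spt}\mu)<\infty$.

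The limit set thus agrees almost everywhere with a union $\Omega$ of components of the complement of $\operatorname{spt}\mu$. We have $|\Omega|=|B_1|$, and $(d^j)^+$ converges uniformly to the distance $d$ to the complement of $\Omega$.

*Step 3: the multiplier.* Use (2.2) with the position vector in each copy. This gives
$$nP(E_k)=(n+1)|B_1|\lambda_k+O(v_k).$$
Hence $\lambda^j\to n/R$ in $L^2(-1,1)$.

*Step 4: rigidity.* We average the inequalities of Lemma 3.1 over $t\in[0,1]$. The difference quotients telescope, and by Step 2 their averages tend to zero.

From (3.1) we get $d\le R$ in $\Omega$. Next take $b=1/R$ in (3.2). Because $|\nabla d_k|=1$, for a test function $\varphi$ we have
$$\int\varphi(1-bd_k)^2\Delta d_k=-\int(1-bd_k)^2\nabla d_k\cdot\nabla\varphi+2b\int\varphi(1-bd_k).$$
This expression passes to the limit, and we obtain (7.1).

Finally integrate (3.3) over space. The Laplacian integrates to zero, and the contribution of $m_k$ is at most $hP_0/l$. The limit of the term with $\lambda_k$ is non-negative. Thus $l^{-1}\int_\Omega e^{-d/l}\le p_\infty$, which is (7.2).

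By Lemma 7.1, $\Omega$ consists of $N=R^{-n-1}$ balls of radius $R$. So $P(\Omega)=(n+1)|\Omega|/R=p_\infty$. By lower semicontinuity $\mu\ge\mathcal H^n\llcorner\partial\Omega$, and the masses agree, so the two measures coincide. Undoing the translations gives $\mathcal B_j$. ∎

*Proof of Theorem 1.1.* Let $\eta>0$. If $t$ is large and $h$ is small depending on $t$, then $P(E^h(t\pm2))$ is close to $p_\infty$. By Proposition 7.2 and contradiction, there is a union of $N$ balls for which all three errors are at most $\eta$ on $[t-1/2,t+1]$.

Let $h\to0$, and pass to a subsequence along which the centres converge. We obtain $\mathcal B(t)$ such that, as $t\to\infty$,
$$\sup_{s\in[t-1/2,t+1]}\Big(|E(s)\triangle\mathcal B(t)|+\operatorname{dist}_{\mathcal H}(\operatorname{spt}\mu_s,\partial\mathcal B(t))+\|\mu_s-\mathcal H^n\llcorner\partial\mathcal B(t)\|_{\rm BL}\Big)\to0.\tag{7.3}$$
We have $p_\infty=NP(B(0,R))=N^{1/(n+1)}P(B_1)$. The convergence of $P(E(t))$ follows from $P(E(t))\le p(t)$ and lower semicontinuity. ∎

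*Proof of Theorem 1.2.* If $P(E(0))<2^{1/(n+1)}P(B_1)$, then $N=1$ because $p_\infty\le P(E(0))$. In general choose $g>0$ with $\limsup\operatorname{gap}(t)>2g$. Call $t$ *good* if $\operatorname{gap}(t)\ge g$.

Fix $\rho$ small depending on $g$, $R$ and the $\delta$ of Theorem 1.3 for $\gamma=1/2$. Let $t$ be large and good. By (7.3), Theorem 1.3 applies around every point of $\partial\mathcal B(t)$, for all $t_0\in[t,t+1]$.

Hence on $[t,t+1/2]$ the boundary consists of $N$ normal graphs over the spheres. By interpolation, their $C^j$ norms tend to zero as $t\to\infty$. The boundary moves with $V=\lambda-H$. Since the volume is constant, $\lambda$ is the average of $H$. Differentiating the equation then gives smoothness in time.

At such times set $e:=P(E)-p_\infty$. We use the familiar inequality (compare [MPS])
$$|e|\le C\|H-\lambda\|_{L^2}^2.\tag{7.4}$$
To see it, move the centres slightly so that the graph functions $\varphi_i$ are orthogonal to the linear functions. The volume constraint gives $\sum_i\int\varphi_i=O(\|\varphi\|_{L^2}^2)$. Hence $e=O(\|\varphi\|_{H^1}^2)$ and $\lambda-n/R=o(1)\|\varphi\|_{H^2}$. Moreover, in $L^2$,
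$$H-n/R=-(\Delta+n/R^2)\varphi_i+o(1)\|\varphi\|_{H^2}.$$
The kernel of $\Delta+n/R^2$ consists of the linear functions. So $\|\varphi\|_{H^2}\le C\|H-\lambda\|_{L^2}$, which proves (7.4).

We have $e'=-\|V\|_{L^2}^2$. By (7.4), $\|V\|_{L^2}\le-C(\operatorname{sgn}(e)|e|^{1/2})'$ almost everywhere. So on any interval $[s,s']$ covered by the above description,
$$|E(s')\triangle E(s)|\le C\sup_{[s,s']}|e|^{1/2}.\tag{7.5}$$

Choose a large $T$ with $\operatorname{gap}(T)>2g$. Suppose $T,T+\frac12,\dots,T+\frac i2$ are good. By (7.5) and Theorem 1.1, $\mathcal B(T+\frac{i+1}2)$ is close to $\mathcal B(T)$, uniformly in $i$. So $T+\frac{i+1}2$ is good as well. By induction the flow is smooth on $[T,\infty)$.

There $e$ decreases to zero, and $e'\le-ce$ by (7.4). By (7.5), $E(t)$ converges exponentially in $L^1$. The limit is a union of $N$ balls at mutual distance at least $g$. Interpolation with the uniform derivative bounds gives exponential convergence in every $C^j$. ∎

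## A Curvature estimates

We need the estimates of Ecker and Huisken [EH] with constants that depend on the forcing only through its $L^2$ norm. The weight in the proof is the one used in [Wa] and [La, Appendix A].

**A.1 Lemma.** *There exists an $l_0>0$ such that the following holds:*

*Let $\tau\le1$ and let $\lambda$ be smooth with $\int_0^\tau\lambda^2\le1$. Let $f_0$ be smooth and periodic with $|Df_0|\le l_0$.*

*Then (1.5) has a smooth periodic solution $f$ on $[0,\tau]$ with initial value $f_0$. Moreover $|Df|\le l_0$ and $|D^jf|\le C_jt^{(1-j)/2}$ for all $j\ge2$.*

*Proof.* It suffices to prove the estimates, since they allow the short time solution to be continued. Directional derivatives of $f$ obey the maximum principle, so $|Df|\le l_0$. Choose $l_0$ such that $\nu\cdot e_{n+1}\ge15/16$, and set $\varphi:=\nu\cdot e_{n+1}-7/8$.

Let $A$ be the second fundamental form. Since $\lambda$ is constant in space, in the normal parametrisation we have
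$$(\partial_t-\Delta)\varphi=|A|^2\nu\cdot e_{n+1}\ge7|A|^2\varphi,$$
$$(\partial_t-\Delta)|A|\le|A|^3+|\lambda||A|^2\le2|A|^3+\lambda^2|A| .$$
Hence $F:=|A|/\varphi$ satisfies, where it is positive,
$$(\partial_t-\Delta)F\le2\varphi^{-1}\nabla\varphi\cdot\nabla F+\lambda^2F-cF^3 .$$
The maximum principle for $e^{-\int\lambda^2}F$ gives $|A|^2\le C/t$.

Suppose $|\nabla^iA|^2\le C_it^{-i-1}$ for all $i<m$. In the evolution of $|\nabla^mA|^2$, the forcing adds only terms bounded by $C|\lambda||\nabla^iA||\nabla^{m-i}A||\nabla^mA|$. By Young's inequality,
$$(\partial_t-\Delta)|\nabla^mA|^2\le-2|\nabla^{m+1}A|^2+(\lambda^2+C_m/t)|\nabla^mA|^2+C_mt^{-m-2}.$$
The corresponding inequality holds for $m-1$. Given $s\le\tau$, apply the maximum principle on $[s/2,s]$ to
$$e^{-\int\lambda^2}\big((t-s/2)|\nabla^mA|^2+K|\nabla^{m-1}A|^2\big),$$
with $K$ large. This gives $|\nabla^mA|^2\le C_ms^{-m-1}$ at time $s$. The bounds on $D^jf$ follow. ∎
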